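\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\BR}{\mathbf{R}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
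\newcommand{\mW}{\mathcal{W}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\bM}{\overline{\mathscr{M}}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\km}{\kappa_{\min}}
\newcommand{\dom}{\backslash}

\title[Limit Multiplicity For Limits of Discrete Series]{Limit Multiplicity For Holomorphic Limits of Discrete Series and The Steinberg Module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power saving for the multiplicities of holomorphic limits of discrete series of $SU(a,b)$ and $Sp_{2g}(\BR)$ as the level runs through split primes. These representations are tempered, so the Sarnak--Xue conjecture predicts no saving for them. To our knowledge, the only tempered representations with a known power saving at prime level were those attached to forms of weight one. As an application, the space of Siegel modular forms of genus two and weight two for $\Gamma(p)$ has dimension $O(p^{10-1/4+\epsilon})$. The bounds are unconditional, and come from combining Galois conjugation of characters of $SL_n(\BF_p)$ or $Sp_{2g}(\BF_p)$ with the geometry of the Shimura variety in characteristic $p$.
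\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

Let $G$ be a semisimple Lie group, and let $\Gamma(\fn)$ run through the principal congruence subgroups of an arithmetic lattice in $G$. For an irreducible unitary representation $\pi$ of $G$, put
\[ m(\pi,\fn)=\dim\Hom_G\big(\pi,L^2(\Gamma(\fn)\dom G)\big). \]
By work of DeGeorge--Wallach \cite{DW} and Savin \cite{Sa}, the ratio of $m(\pi,\fn)$ to the index $[\Gamma(1):\Gamma(\fn)]$ has a positive limit along towers if $\pi$ is in the discrete series, and tends to zero otherwise. The first quantitative question about this limit is the following.

\begin{question}\label{question}
Suppose that $\pi$ is not in the discrete series. Is there $\delta>0$ such that $m(\pi,\fn)\ll[\Gamma(1):\Gamma(\fn)]^{1-\delta}$?
\end{question}

When $\pi$ is not tempered, the slow decay of its matrix coefficients produces a saving, and the problem is to find the best exponent. Sarnak--Xue \cite{SX} conjectured that one can take $1-\delta=2/p(\pi)+\epsilon$, where $p(\pi)$ is the infimum of the $p\geq2$ such that the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$. For cohomological representations, this has been studied through endoscopy by Marshall--Shin \cite{MS}, Gerbelli-Gauthier \cite{GG}, Dalal--Gerbelli-Gauthier \cite{DGG} and Evra--Gerbelli-Gauthier--Gustafsson \cite{EGG}.

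This article concerns tempered $\pi$. Then $p(\pi)=2$, and the conjecture says nothing. The representation lies in the continuous part of the support of the Plancherel measure, and test functions supported within the injectivity radius only save a power of the logarithm of the index.

Two methods are known to do better. Calegari--Emerton \cite{CE} used Iwasawa theory to obtain a power saving for cohomological $\pi$ in towers $\Gamma(\fp^n)$; there are counterparts in the weight aspect, due to Marshall \cite{Ma} and Fu \cite{Fu} among others. The prime $\fp$ is fixed in \cite{CE}, and the method gives no information when the level runs through primes. In that direction, Duke \cite{Du} proved a power saving for modular forms of weight one, that is, for the limit of discrete series of $SL_2(\BR)$. His result was improved and extended by Michel--Venkatesh \cite{MV}. These proofs use the finiteness of the image of the associated Galois representations, which fails already for Siegel forms of genus two and weight two. We know of no other tempered representation for which Question \ref{question} has been answered at prime level.

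\subsection{Main Theorem}
We treat all holomorphic limits of discrete series in the following two settings. The first is that of \cite{GG}.
\begin{itemize}
\item[(U)] $E/F$ is a CM extension with $F\neq\BQ$, and we fix a Hermitian $\mO_E$-lattice which has signature $(a,b)$ at one real place, with $a,b\geq1$, and is definite at the others. Then $G=SU(a,b)$, and $\Gamma(\fn)$ is the principal congruence subgroup of level $\fn\subset\mO_F$ of the special unitary group of the lattice.
\item[(S)] $E=F=\BQ$, $G=Sp_{2g}(\BR)$ with $g\geq2$, and $\Gamma(\fn)\subset Sp_{2g}(\BZ)$.
\end{itemize}
Let $r$ be the absolute rank of $G$, equal to $a+b-1$ or $g$ respectively.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible unitary lowest weight representation of $G$ which is not in the discrete series, for example a holomorphic limit of discrete series. Let $p$ be a prime that splits completely in $E$, let $\fp$ be a prime of $F$ above $p$, and let $\fn$ be prime to $p$. Then
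\[ m(\pi,\fn\fp)\ll_\epsilon[\Gamma(1):\Gamma(\fn\fp)]\cdot p^{-\frac1{r+2}+\epsilon}. \]
The implied constant is independent of $\fp$ and $\fn$.
\end{theorem}

In case (S) there is no condition on $p$. The proof bounds the full space $M_\kappa(\Gamma(p))$ of Siegel modular forms of weight $\kappa=(\kappa_1\geq\dots\geq\kappa_g)$.

\begin{corollary}\label{siegel}
If $\kappa_g\leq g$, then $\dim M_\kappa(\Gamma(p))\ll_{\kappa,\epsilon}p^{2g^2+g-\frac1{g+2}+\epsilon}$. In particular, in genus two,
\[ \dim M_2(\Gamma(p))\ll_\epsilon p^{10-\frac14+\epsilon}. \]
\end{corollary}

The range of weights is optimal: for $\kappa_g\geq g+1$ we are in the discrete series, and no saving is possible.

\subsubsection{Outline of the Proof}
Let $\MM$ be the space of holomorphic automorphic forms of the relevant weight and of level $\fn\fp$. It is a representation of a finite group $\sG$, equal to $SL_{a+b}(\BF_p)$ or $Sp_{2g}(\BF_p)$. We reduce $\MM$ modulo the same prime $p$ that appears in the level, and obtain a modular representation $\bM$. The role of test functions is played by the projective modules $\St\otimes V$, where $\St$ is the Steinberg module and $V$ is a polynomial representation of degree $R<p$. The steps are as follows.
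\begin{enumerate}
\item[(i)] (\S\ref{sec:heis}) A form coming from the highest weight vector of $\St$ is an average over a Heisenberg subgroup of $\sG$. It is therefore nearly divisible by $p^r$ along certain components of the special fibre.
\item[(ii)] (\S\ref{sec:restrict}) We restrict the form to a Zariski dense family of Shimura curves. Divisibility along one component forces zeros at the supersingular points of the others. Outside the discrete series, these zeros use up almost all of the degree of the relevant line bundle.
\item[(iii)] (\S\ref{sec:key}) The form thus cannot vanish to high order along a general hyperplane section. Counting Taylor coefficients, we bound $\dim\Hom_\sG(\St\otimes V,\bM)$ by $R/p$ times the trivial bound.
\item[(iv)] (\S\ref{sec:limit}) The module $\St\otimes V$ only detects a small proportion of the irreducible characters of $\sG$, but its Galois conjugates together detect almost all of them. The character of $\MM$ takes values in a fixed number field, so the bound (iii) applies to enough of these conjugates.
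\end{enumerate}

\begin{remark}
The argument needs one large split prime dividing the level exactly once, and it needs $\pi$ to be detected by global sections of a vector bundle. It does not answer Question \ref{question} for levels with only small prime factors, or for other tempered representations, such as those contributing to the first Betti number of hyperbolic $3$-manifolds. We do not expect the exponent $1/(r+2)$ to be sharp.
\end{remark}

Several ingredients have well-known antecedents. The exchange of level $p$ for weight modulo $p$ goes back to Serre \cite{Se}. Restriction to modular curves was used by Poor--Yuen \cite{PY} to determine spaces of Siegel forms of low weight. Step (ii) is in the spirit of the vanishing theorems for mod $p$ automorphic forms of Goldring--Koskivirta \cite{GK}. The count in step (iii) is the one underlying Okounkov bodies \cite{LM}.

\subsection{Conditionality}
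The results are unconditional, and use neither the trace formula nor the endoscopic classification. The deep inputs are the density of ordinary Hecke orbits and the monodromy of Igusa covers, stated below as Theorems \ref{hecke} and \ref{igusa}.

\section{Shimura Varieties, Level Structures, and Special Curves}

\subsection{Notation}\label{sec:notation}
In case (U), put $n=a+b$ and $d=ab$. In case (S), put $a=b=g$, $n=2g$ and $d=g(g+1)/2$. Implied constants depend only on $\Gamma(1)$ and on the weight $\kappa$ introduced below. Until \S\ref{sec:end}, the prime $p$ is assumed to be large in terms of these data.

Let $k$ be an uncountable algebraically closed field of characteristic $p$. Put $\mO=W(k)[\zeta_p]$ and $L=\mO[1/p]$, and normalize the valuation of $L$ so that $p$ has valuation $1$.

\subsubsection{Finite Groups}
Let $\Lambda=\BF_p^n$, equipped with a symplectic form in case (S). Let $\sG\subset\widetilde\sG$ be $SL(\Lambda)\subset GL(\Lambda)$ in case (U), and $Sp(\Lambda)\subset GSp(\Lambda)$ in case (S). Let $\fg$ be the Lie algebra over $k$ of the algebraic group underlying $\sG$. Let $\Gr$ be the set of $a$-dimensional subspaces of $\Lambda$, required to be Lagrangian in case (S). For $x\in\Gr$, the subgroup $\sN_x\subset\sG$ acting trivially on $x$ and on $\Lambda/x$ is abelian of order $p^d$.

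A \emph{frame} is a basis $\be=(e_1,\dots,e_n)$ of $\Lambda$, such that in case (S) the vectors $e_i$ and $e_j$ are orthogonal unless $i+j=n+1$. A frame determines subspaces
\[ x'=\langle e_{b+1},\dots,e_{n-1}\rangle,\qquad x=\langle e_n\rangle\oplus x',\qquad x^*=\langle e_1\rangle\oplus x', \]
with $x,x^*\in\Gr$. It also determines the following subgroups.
\begin{itemize}
\item[-] The derived group $M$ of the algebraic Levi subgroup stabilizing $\langle e_1,\dots,e_b\rangle$ and $x$. It is isomorphic to $SL_b\times SL_a$ or to $SL_g$. Its lower unitriangular subgroup is denoted by $U^-$.
\item[-] The Heisenberg group $\sH\subset\sG$, which acts trivially on the graded pieces of $0\subset\langle e_1\rangle\subset\langle e_1,\dots,e_{n-1}\rangle\subset\Lambda$. It has order $p^{2r-1}$.
\item[-] The abelian group $\sA=\sH\cap\sN_{x^*}$, which contains $[\sH,\sH]$.
\end{itemize}
The group $\sA$ has order $p^r$. Indeed, in case (U) it is the space of linear maps $\Lambda/x^*\to x^*$ sending a given hyperplane into a given line, of dimension $a+b-1$. In case (S) it is the space of quadratic forms on $\Lambda/x^*$ vanishing on a given hyperplane, of dimension $g$.

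\subsubsection{The Steinberg Module}
Highest weights are taken with respect to the upper triangular Borel subgroup of a frame. Let $\St$ be the irreducible algebraic representation over $k$ of highest weight $(p-1)\rho$, and let $v_\be$ be a highest weight vector. We use the following standard facts; see \cite{Hu} and \cite[II.2.11, II.3.17, II.3.18]{Ja}.
\begin{itemize}
\item[(St1)] For any finite-dimensional $k[\sG]$-module $V$, the module $\St\otimes V$ is projective, hence free over every $p$-subgroup. It lifts to a projective $\mO[\sG]$-module with character $\chi_\St\chi_V$, where $\chi_V$ is the Brauer character of $V$. Here $\chi_\St(s)=\pm|C_\sG(s)|_p$ if $s$ is semisimple, and $\chi_\St(s)=0$ otherwise.
\item[(St2)] The translates of $v_\be$ under $\sN_xU^-(\BF_p)$ span $\St$.
\item[(St3)] The $M$-module generated by $v_\be$ is the Steinberg module $\St_M$. Its tensor product with the Frobenius twist of an irreducible algebraic $M$-module is irreducible.
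\end{itemize}
We say that $V$ has \emph{degree at most $R$} if its matrix coefficients are polynomials of degree at most $R$ in the matrix entries.

\subsection{Automorphic Forms}
Consider the PEL Shimura variety of the unitary or symplectic similitude group \cite{Ko}, over the Galois closure $E_0\subset\BC$ of $E$. Let $X_0$ be the variety of principal level $3$, and let $X\to X_0$ be the finite \'etale cover of principal level $(3)\cap\fn$. Both are smooth of dimension $d$, and carry a universal abelian scheme $\mA$.

In case (U), let $\sigma,\bar\sigma:E\to E_0$ lie above the indefinite place, and let $\omega_1,\omega_2$ be the corresponding summands of the Hodge bundle, of ranks $a,b$. A weight is a pair $\kappa=(\kappa',\kappa'')$ of nonincreasing sequences of integers of lengths $a,b$. With $S$ denoting Schur functors, put
\[ \mW=S_{\kappa'}(\omega_1)\otimes S_{\kappa''}(\omega_2),\qquad\km=\kappa'_a+\kappa''_b. \]
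In case (S), let $\omega_1$ be the Hodge bundle, and put $\mW=S_\kappa(\omega_1)$ and $\km=\kappa_g$. The canonical bundle has $\km=r+1$. \emph{We fix a weight with $\km\leq r$.}

Embed $E_0$ in $\BQ_p\subset L$ so that, in case (U), $\sigma$ induces a place $w$ of $E$ above $\fp$. In case (S) put $w=p$. Let $X(\fp)\to X$ be the $\widetilde\sG$-torsor of isomorphisms $\alpha:\Lambda\to\mA[w]$, required to be similitudes in case (S). Our object of study is
\[ \MM=H^0(X(\fp)_L,\mW), \]
with the action $(\gamma f)(\alpha)=f(\alpha\gamma)$. By the Koecher principle in case (S), it is the usual finite-dimensional space of modular forms. Since $X(\fp)$, $\mW$ and the action are defined over $E_0$,
\begin{equation}\label{rational}
\text{the character $\chi_\MM$ of $\sG$ on $\MM$ takes values in $E_0$.}
\end{equation}
Put $\iota=(p-1)\deg(X/X_0)$, so that $X(\fp)\to X_0$ has degree $\iota|\sG|$.

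\subsubsection{A Projection}\label{sec:proj}
Let $X_0^*$ be $X_0$ in case (U), and its minimal compactification \cite{FC} in case (S). It is projective, and $\omega=\det\omega_1$ is ample on it. Independently of $\fp$ and $\fn$, choose integers $e,c\geq1$, a finite morphism
\[ \varphi:X_0^*\to\BP^d\quad\text{with}\quad\varphi^*\mO(1)=\omega^e, \]
and an embedding of $\mW$ as a subbundle of a sum of copies of $\omega^{ec}$ over $X_0$. Since $p$ is large, these data extend to the integral models over $\mO$, and $\varphi$ is finite and generically \'etale on the special fibre.

\subsection{The Ordinary Locus}
Let $\mX$ be the smooth moduli scheme over $\mO$ extending $X_L$. The $p$-divisible group $\mG=\mA[w^\infty]$ has height $n$ and dimension $a$. We have $\omega_1=\omega_\mG$, and $\omega_2\simeq\omega_{\mG^\vee}$ in case (U). As $p$ splits completely, the ordinary locus $\mX_k^{\rm ord}$ is dense in $\mX_k$ \cite{We}.

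For $x\in\Gr$, let $\Ig_x\to\mX_k^{\rm ord}$ be the Igusa cover. It classifies isomorphisms $\Lambda/x\simeq\mG[p]^{\text{\'et}}$ and $x^\vee\simeq\mG^\vee[p]^{\text{\'et}}$, compatible with the polarization up to a scalar in case (S). It is a torsor under the Levi quotient of the stabilizer of $x$ in $\widetilde\sG$. Over $\Ig_x$, the maps $d\log$ identify $\omega_1$ and $\omega_2$ with the constant bundles with fibres $x^\vee\otimes k$ and $(\Lambda/x)\otimes k$. Thus sections of $\mW$ become functions with values in
\[ W_x=S_{\kappa'}(x^\vee\otimes k)\otimes S_{\kappa''}((\Lambda/x)\otimes k),\quad\text{respectively}\quad W_x=S_\kappa(x^\vee\otimes k). \]
If $x$ comes from a frame $\be$, then $W_x$ is an algebraic representation of $M$, irreducible since $p$ is large. Let $w_\be$ be a highest weight vector of the dual $W_x^*$. It extracts the coefficient of the lowest weight vector of $W_x$. That vector has degree $\kappa'_a$ in $e_n^\vee$ and $\kappa''_b$ in $e_1$ in case (U), and degree $\kappa_g$ in $e_n^\vee$ in case (S).

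Let $\mY$ be the normalization of $\mX$ in $X(\fp)_L$, and let $Y\subset\mY_k$ be the preimage of $\mX_k^{\rm ord}$.

\begin{lemma}\label{serretate}
The scheme $\mY$ is smooth over $\mO$ along $Y$. There is a $\widetilde\sG$-equivariant decomposition $Y=\bigsqcup_{x\in\Gr}Y_x$, with finite bijective morphisms $Y_x\to\Ig_x$. At $z\in Y_x(k)$, the map of completed local rings is
\[ \widehat\mO_{\mX}=\mO[[q_1-1,\dots,q_d-1]]\ \subset\ \mO[[q_1^{1/p}-1,\dots,q_d^{1/p}-1]]=\widehat\mO_{\mY,z}. \]
The stabilizer of $z$ is $\sN_x$, and it multiplies the $q_i^{1/p}$ by $p$-th roots of unity.
\end{lemma}

\begin{proof}
By normality, $\alpha$ extends to a homomorphism $\Lambda\to\mG[p](\mY)$. Using $\zeta_p$, the dual level structure extends to $\Lambda^\vee\to\mG^\vee[p](\mY)$. Over $Y$, the kernel of $\Lambda\to\mG[p]^{\text{\'et}}$ is locally constant, and we let $Y_x$ be the locus where it equals $x$.

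By Serre--Tate theory \cite{Ka}, over the completed local ring of $\mX$ at an ordinary point, $\mG[p]$ is the extension of $(\BZ/p)^b$ by $\mu_p^a$ whose Kummer classes are the Serre--Tate coordinates $q_i$. These form an $a\times b$ matrix, symmetric in case (S). After inverting $p$, the cover $X(\fp)$ therefore pulls back to a disjoint union of copies of the Kummer cover obtained by adjoining all the $q_i^{1/p}$. The copies are indexed by the choices of $x\in\Gr$ and of a point in the fibre of $\Ig_x$, and each has Galois group $\sN_x$. The ring on the right above is regular, and normalization commutes with completion for excellent rings. All the assertions follow.
\end{proof}

For $f\in\MM$, let $\ord_x(f)$ be the least valuation of $f$ along the components of $Y_x$. Equivalently, it is the least valuation of a coefficient in the expansions of $f$ at the points of $Y_x$. Every connected component of $\mY$ meets $Y$, so
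\[ \MM^\circ=\{f\in\MM:\ord_x(f)\geq0\text{ for all }x\in\Gr\} \]
is a $\sG$-stable lattice. Its reduction $\bM=\MM^\circ\otimes_\mO k$ embeds in $H^0(Y,\mW)$, and we write $\bar f$ for the image of $f$. Note that $\sN_x$ acts trivially on $H^0(Y_x,\mW)$.

We will need two global results.

\begin{theorem}[Chai \cite{Ch} in case (S), van Hoften \cite{vH}]\label{hecke}
The prime-to-$p$ Hecke orbit of an ordinary point of $\mX(\overline\BF_p)$ is Zariski dense in the special fibre.
\end{theorem}

\begin{theorem}[{\cite[V.7]{FC}}, \cite{Hi}]\label{igusa}
Over each connected component of $\mX_k^{\rm ord}$, the monodromy group of $\Ig_x$ contains $M(\BF_p)$.
\end{theorem}

\subsection{Special Curves}\label{sec:curves}
In case (S), multiply the universal elliptic curve by $g-1$ copies of the canonical lift of an ordinary elliptic curve over $\overline\BF_p$. This maps a modular curve to $\mX$. In case (U), write the Hermitian space as the orthogonal sum of a plane of signature $(1,1)$ at the indefinite place and of $n-2$ lines. This maps a unitary Shimura curve to $\mX$, and the lines contribute constant CM abelian schemes.

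A \emph{special curve} $j:\mC\to\mX$ is a connected component over $\mO$ of a prime-to-$p$ Hecke translate of this map, taken at sufficiently small level prime to $p$. Its special fibre is defined over $\overline\BF_p$, and
\[ j^*\mG=\mH\times\mG',\qquad\mG'\simeq\mu_{p^\infty}^{a-1}\times(\BQ_p/\BZ_p)^{b-1}, \]
where $\mH$ has height $2$ and dimension $1$ and is everywhere versal. In case (S) the decomposition is orthogonal, and we add the cusps to $\mC$ and to its covers. Then $\varphi\circ j$ extends to the cusps, and forms in $\MM$ restrict to forms which are holomorphic there.

Put $\delta=\deg\omega_\mH>0$. The Hasse invariants of $\mH$ and $\mH^\vee$ have simple zeros, located at the supersingular points. Hence there are $(p-1)\delta$ such points, and $\deg\omega_{\mH^\vee}=\delta$.

Let $\mC_0\to\mC$ classify subgroups of order $p$ of $\mH$. Its special fibre is the union of two smooth curves $Z_{\rm can}$ and $Z$. On $Z_{\rm can}$ the subgroup is the kernel of Frobenius, and $Z\to\mC_k$ is purely inseparable of degree $p$. The two curves cross once above each supersingular point, with completed local ring $\mO[[u,u']]/(uu'-p)$. See \cite[Ch.~13]{KM} and \cite[\S3]{TY}.

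Now fix a frame. Choose an isomorphism $\alpha':\langle e_2,\dots,e_{n-1}\rangle\to\mG'[p](L)$ which carries $x'$ to the multiplicative part, and is a similitude in case (S). Let $C(p)\to\mC_L$ classify isomorphisms $\alpha'':\langle e_1,e_n\rangle\to\mH[p]$, with the same multiplier as $\alpha'$ in case (S). It is a Galois cover with group $GL_2(\BF_p)$ or $SL_2(\BF_p)$. Its quotient by the stabilizer $\sB$ of the line $\langle e_1\rangle$ is $\mC_{0,L}$.

Lemma \ref{serretate} applies equally to $C(p)$, and gives curves $Y^C_\ell$ indexed by the lines $\ell\subset\langle e_1,e_n\rangle$. The curve $Y^C_{\langle e_1\rangle}$ lies above $Z_{\rm can}$, and the others lie above $Z$. The map $C(p)\to X(\fp)_L$ given by $\alpha''\oplus\alpha'$ extends to the normalizations, and sends $Y^C_\ell$ to $Y_{\ell\oplus x'}$. In particular, it sends $Y^C_{\langle e_1\rangle}$ to $Y_{x^*}$ and $Y^C_{\langle e_n\rangle}$ to $Y_x$.

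\begin{lemma}\label{dense}
As $\mC$ and $\alpha'$ vary, the images of the $Y^C_{\langle e_n\rangle}$ are Zariski dense in $Y_x$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the closure of their union. By Theorem \ref{hecke} it surjects onto $\mX_k^{\rm ord}$, so it contains a component of $Y_x$ above each component of $\mX_k^{\rm ord}$. By Theorem \ref{igusa}, the diagonal torus of $\widetilde\sG$ acts transitively on the components above a given one. This torus preserves the decomposition of $\Lambda$ used to define $\alpha''\oplus\alpha'$, so it preserves $\Sigma$.
\end{proof}

\section{Upper Bounds from the Special Fibre}

In this section we bound $\Hom_\sG(\St\otimes V,\bM)$ for $V$ of small degree.

\subsection{Leading Exponents}
Let $\Omega\subset\BP^d_k$ be a nonempty open set, defined over $\overline\BF_p$, above which $\varphi$ is \'etale with fibres consisting of ordinary interior points. Since $k$ is uncountable, there is a hyperplane of $\BP^d_k$ containing no point of $\BP^d(\overline\BF_p)$. It meets $\Omega$, since it is not defined over $\overline\BF_p$. Choose coordinates $z_0,\dots,z_d$ on $\BP^d_\mO$ such that this hyperplane is $z_1=0$ and $o=(1:0:\dots:0)$ lies in $\Omega$. Put $t_i=z_i/z_0$.

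By Lemma \ref{serretate}, the completed local ring of $Y$ at each point above $o$ is $k[[t_1^{1/p},\dots,t_d^{1/p}]]$. Every component of $Y$ contains such a point. For nonzero $\bar f\in\bM$, let $\nu(\bar f)\in\BZ_{\geq0}^d$ be the lexicographically least $\nu$ such that $t^{\nu/p}$ occurs in the expansion of $\bar f$ at some point above $o$. This does not depend on the choice of local bases of $\mW$.

\begin{lemma}\label{exponent}
Let $\nu=\nu(\bar f)$. Then:
\begin{itemize}
\item[(i)] $\nu_1+\dots+\nu_d\leq cp$;
\item[(ii)] everywhere on $Y$, the $p$-th powers of the local coordinates of $\bar f$ are divisible by $z_1^{\nu_1}$. We abbreviate this as $z_1^{\nu_1}\mid\bar f^p$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Lift $\bar f$ to $f\in\MM^\circ$. Under the embedding of \S\ref{sec:proj}, some component $f'$ of $f$ is a section of $\omega^{ec}$ whose reduction has the same leading exponent. The minimal compactification of $X(\fp)_L$ is finite over $\BP^d_L$, and $f'$ extends to it. So the $m$-th coefficient of the characteristic polynomial of $f'/z_0^c$ for this map is a polynomial in $t$ of degree at most $mc$.

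We can also compute this characteristic polynomial over $\mO[[t]]$. It has integral coefficients, and the roots of its reduction are the expansions of $\bar f'/z_0^c$ at the points above $o$, each taken $p^d$ times. Let $m\geq1$ be the number of roots with leading monomial $t^{\nu/p}$. The other roots are zero or have larger leading exponent, so the $m$-th coefficient has leading monomial $t^{m\nu/p}$. Comparing degrees gives (i).

(ii) Each irreducible component of $\{z_1=0\}\subset Y$ dominates the hyperplane. Since $Y$ is finite above $\Omega$, the component contains a point above $o$. The divisibility holds in the local ring at that point, hence at the generic point of the component. Since $Y$ is smooth, it holds everywhere.
\end{proof}

\subsection{Averages over the Heisenberg Group}\label{sec:heis}
Fix a frame $\be$. The logarithm identifies $\sH$ with its Lie algebra $\fh\simeq\BF_p^{2r-1}$, and the matrix entries of $h\in\sH$ are polynomials of degree at most $2$ in $\log h$.

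\begin{lemma}\label{small}
Let $V$ be a $k[\sG]$-module whose matrix coefficients on $\sH$ are polynomials of degree at most $D$ in $\log h$. Let $\Phi\in\Hom_\sG(\St\otimes V,\bM)$ and $v\in V$. Then $\Phi(v_\be\otimes v)$ has a lift $f\in\MM^\circ$ with
\[ \ord_{x^*}(f)\geq r-\frac D{p-1}. \]
\end{lemma}

\begin{proof}
The vector $v_\be$ is fixed by $\sH$, and $\St$ is free over $k[\sH]$. So $v_\be=\sum_{h\in\sH}hv'$ for some $v'\in\St$, and
\[ v_\be\otimes v=\sum_{h\in\sH}h\,(v'\otimes h^{-1}v). \]
Expanding $h^{-1}v$ in a basis, we see that $\Phi(v_\be\otimes v)$ is a sum of terms $\sum_hP(h)\,h\bar f_0$. Here $f_0\in\MM^\circ$, and $P=\prod_i\xi_i^{m_i}$ is a monomial of degree at most $D$ in the coordinates $\xi_i$ of $\log h$. Regard $P$ as integer-valued by taking $\xi_i\in\{0,\dots,p-1\}$. It suffices to prove the inequality for $f=\sum_hP(h)\,hf_0$.

If $\zeta^p=1$ and $m\geq0$, then
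\[ \sum_{\xi=0}^{p-1}\xi^m\zeta^\xi=\sum_{i=0}^{p-1}(\zeta-1)^i\sum_{\xi=0}^{p-1}\xi^m\binom\xi i \]
has valuation at least $1-m/(p-1)$, because the inner sum is divisible by $p$ when $i+m<p-1$. Taking the product over the coordinates, the sum of $P$ against any additive character of $\fh$ has valuation at least $2r-1-D/(p-1)$.

Fix $h\in\sH$. As $\sA\supset[\sH,\sH]$, the map
\[ \gamma\mapsto\log(\gamma h)=\log\gamma+\log h+\tfrac12[\log\gamma,\log h] \]
is an affine bijection from $\sA$ onto an affine subspace of $\fh$ of codimension $r-1$. A character $\psi$ of $\sA$, transported to this subspace and extended by zero, is $p^{-(r-1)}$ times an $\mO$-linear combination of characters of $\fh$. Therefore
\begin{equation}\label{gauss}
\sum_{\gamma\in\sA}P(\gamma h)\psi(\gamma)\quad\text{has valuation at least}\quad r-\frac D{p-1}.
\end{equation}
Now write $f=\sum_{h\in\sA\dom\sH}\sum_{\gamma\in\sA}P(\gamma h)\,\gamma(hf_0)$. At a point of $Y_{x^*}$, Lemma \ref{serretate} expresses $hf_0$ as a sum of terms $q^{\beta/p}f_\beta$, where $f_\beta$ is an integral section of $\mW$ over $\widehat\mO_\mX$. Each term is an eigenvector for $\sA\subset\sN_{x^*}$, so the lemma follows from \eqref{gauss}.
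\end{proof}

\subsection{Restriction to Special Curves}\label{sec:restrict}

\begin{proposition}\label{vanish}
Fix a frame $\be$. Let $f\in\MM^\circ$ satisfy $\ord_{x^*}(f)\geq s$ and $z_1^T\mid\bar f^p$, where $T\geq0$ and
\[ eT+(p-1)s>p\,\km. \]
Then the function $\langle w_\be,\bar f\rangle$ vanishes identically on $Y_x$.
\end{proposition}

\begin{proof}
By Lemma \ref{dense}, it suffices to prove the vanishing on $Y^C_{\langle e_n\rangle}$ for each $\mC$ and $\alpha'$. The level structure $\alpha'$ gives bases of $\omega_{\mG'}\otimes k$ and $\omega_{\mG'^\vee}\otimes k$. Lifting them to $\mO$ splits $j^*\omega_1$ and $j^*\omega_2$ into line bundles, and so decomposes $j^*\mW$ into weight spaces. The lowest one is
\[ \mL=\omega_\mH^{\kappa'_a}\otimes\omega_{\mH^\vee}^{\kappa''_b},\quad\text{respectively}\quad\mL=\omega_\mH^{\kappa_g}, \]
of degree $\km\delta$. Let $f_C$ be the component in $\mL$ of the pullback of $f$ to $C(p)$. On $Y^C_{\langle e_n\rangle}$, its reduction is $\langle w_\be,\bar f\rangle$. Suppose that this is nonzero.

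Let $\theta$ be the $m$-th elementary symmetric function of the translates $\gamma f_C$ for $\gamma\in\sB$. It is a section of $\mL^m$ on $\mC_{0,L}$. It is integral along $Z$ and $Z_{\rm can}$, so it extends to the normal scheme $\mC_0$. We can choose $m\geq1$ such that its reduction $\bar\theta$ on $Z$ is nonzero. We now count the zeros of $\bar\theta$, of which there are $mp\km\delta$ in all.

The group $\sB$ preserves $Y^C_{\langle e_1\rangle}$, which maps to $Y_{x^*}$. So $\theta$ has valuation at least $ms$ along $Z_{\rm can}$. At a supersingular point, write $\theta=\sum_{i\geq0}a_iu^i+\sum_{i>0}a'_iu'^i$, where $u$ is the parameter on $Z$. Along $Z_{\rm can}$ we have $u=p/u'$ with $u'$ a unit, so $a_ip^i$ has valuation at least $ms$. Thus $\bar a_i=0$ for $i<ms$. This gives at least $ms(p-1)\delta$ supersingular zeros.

The section $z_1$ of $j^*\omega^e\simeq\omega_\mH^e$ has $ep\delta$ zeros on $Z$. None is supersingular or a cusp, since those points map to $\BP^d(\overline\BF_p)$. On the ordinary locus, $z_1^T$ divides each $(\gamma\bar f_C)^p$, so $z_1^{mT}$ divides $\bar\theta^p$. This gives at least $meT\delta$ further zeros.

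Altogether $eT+(p-1)s\leq p\km$, contrary to the assumption.
\end{proof}

\subsection{The Bound for Projective Modules}\label{sec:key}
Proposition \ref{vanish} controls only one coordinate of a vector-valued form. To recover the others, we vary the frame and differentiate.

\begin{lemma}\label{interpolate}
There is an integer $J$, independent of $p$, with the following property. Fix a frame $\be$, and let $\beta$ be a linear form on $\St_M\otimes W_x^*$. Suppose that
\[ \beta(\xi_1\cdots\xi_i\,u_0v_\be\otimes u_0w_\be)=0 \]
for all $u_0\in U^-(\BF_p)$, all $0\leq i<J$ and all $\xi_1,\dots,\xi_i\in\operatorname{Lie}M$. Then $\beta=0$.
\end{lemma}

\begin{proof}
If $M$ is trivial there is nothing to prove. Otherwise let $\mathrm{Fr}$ be the Frobenius of $U^-$, and put
\[ Q(u)=\beta\big(uv_\be\otimes\mathrm{Fr}(u)w_\be\big),\qquad u\in U^-(k). \]
The weights of $\St_M$ and of the Frobenius twist of $W_x^*$ are $O(p)$. So $Q$ is a polynomial of degree less than $Jp$ in the entries of $u$, for some $J$ independent of $p$. We may assume $p>J$.

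Near $u_0\in U^-(\BF_p)$, the map $\mathrm{Fr}$ is constant up to terms of order $p$. The Taylor coefficients of $uv_\be$ of order less than $J$ are linear combinations of the vectors $\xi_1\cdots\xi_iu_0v_\be$ with $i<J$. Hence $Q$ vanishes to order at least $J$ at every $\BF_p$-point of the affine space $U^-$. For a nonzero polynomial $Q$ in $l$ variables, the orders of vanishing at the points of $\BF_p^l$ add up to at most $p^{l-1}\deg Q$; this is the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. So $Q=0$. By (St3), the vectors $uv_\be\otimes\mathrm{Fr}(u)w_\be$ span $\St_M\otimes W_x^*$, and therefore $\beta=0$.
\end{proof}

We can now prove our main technical result.

\begin{theorem}\label{key}
Let $R\geq1$, and let $V$ be a $k[\sG]$-module of degree at most $R$. Then
\[ \dim\Hom_\sG(\St\otimes V,\bM)\ll\frac Rp\cdot\iota\cdot\dim(\St\otimes V). \]
\end{theorem}

\begin{proof}
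For nonzero $\Phi\in\Hom_\sG(\St\otimes V,\bM)$, let $\nu(\Phi)$ be the least leading exponent of a nonzero form in its image, and let $T$ be the first coordinate of $\nu(\Phi)$. Put $D=2R+4J$. We claim that
\begin{equation}\label{claim}
eT\leq D+r.
\end{equation}

Suppose not. By Lemma \ref{exponent}(ii), $z_1^T\mid\bar f^p$ for every $\bar f$ in the image of $\Phi$. Let $\be$ be any frame, let $v\in V$, and let $\xi_1,\dots,\xi_i\in\fg$ with $i<J$. The action map $\St\otimes\fg^{\otimes i}\to\St$ is $\sG$-equivariant, and the matrix coefficients of $\fg^{\otimes i}\otimes V$ on $\sH$ have degree at most $D$ in $\log h$. Applying Lemma \ref{small} to $\fg^{\otimes i}\otimes V$, we find a lift $f\in\MM^\circ$ of $\Phi(\xi_1\cdots\xi_iv_\be\otimes v)$ with $\ord_{x^*}(f)\geq s:=r-D/(p-1)$. Now
\[ eT+(p-1)s>D+r+(p-1)r-D=pr\geq p\km. \]
This is the only place where we use the assumption on the weight. Proposition \ref{vanish} gives
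\[ \big\langle w_\be,\Phi(\xi_1\cdots\xi_iv_\be\otimes v)\big\rangle=0\quad\text{on }Y_x. \]

Apply this to the frames $u_0\be$ with $u_0\in U^-(\BF_p)$, which all have the same $x$. For each $z\in Y_x(k)$ and $v\in V$, the linear form $y\otimes y'\mapsto\langle y',\Phi(y\otimes v)(z)\rangle$ on $\St_M\otimes W_x^*$ satisfies the hypothesis of Lemma \ref{interpolate}. So $\Phi(\St_M\otimes V)$ vanishes on $Y_x$. By (St2), the $\sN_x$-translates of $\St_M\otimes V$ span $\St\otimes V$, so the whole image of $\Phi$ vanishes on $Y_x$. As $\sG$ is transitive on $\Gr$, we get $\Phi=0$. This contradiction proves \eqref{claim}.

By \eqref{claim} and Lemma \ref{exponent}(i), there are $O(Rp^{d-1})$ possible values of $\nu(\Phi)$. Filter the space of $\Phi$ by these values. Taking the coefficient of $t^{\nu/p}$ embeds each graded piece in
\[ \Hom_\sG\Big(\St\otimes V,\ \bigoplus_{z\in Y,\ z\mapsto o}\mW_z\Big). \]
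The points above $o$ form $\iota\deg\varphi$ orbits under $\sG$. Each stabilizer is a group $\sN_x$ of order $p^d$, which acts trivially on the fibre $\mW_z$. By Frobenius reciprocity and (St1), this space has dimension $O(\iota\,p^{-d}\dim(\St\otimes V))$. Multiplying the two bounds gives the theorem.
\end{proof}

\section{Limit Multiplicity}\label{sec:limit}

We now deduce a bound on $\dim\MM$. Fix an embedding into $\BC$ of the algebraic closure of $\BQ$ in $\overline L$, and regard all characters and Brauer characters as complex-valued. Write $\chi_\MM=\sum_\tau m_\tau\chi_\tau$, where $\tau$ runs over the irreducible complex representations of $\sG$.

\begin{lemma}\label{trivial}
We have $m_\tau\ll\iota\dim\tau$. For any Shimura variety $X'$ covering $X_0$, we have $\dim H^0(X',\mW)\ll\deg(X'/X_0)$.
\end{lemma}

\begin{proof}
Work over $\BC$, and expand forms at the points above a general point of $\BP^d(\BC)$. These points form $\iota\deg\varphi$ free $\sG$-orbits. The proof of Lemma \ref{exponent}(i) shows that the leading monomial of a nonzero form has degree at most $c$. So $\Hom_\sG(\tau,H^0(X(\fp)_\BC,\mW))$ has a filtration with $O(1)$ graded pieces, each of dimension $O(\iota\dim\tau)$. The same argument without the group action gives the second bound.
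\end{proof}

\subsection{Choice of Test Functions.}
Let $1\leq R\leq p$ be an integer, and put
\[ V=\Big(\bigoplus_{i=0}^R\Sym^i(\Lambda\otimes k)\Big)^{\otimes(r+1)}. \]
This module has degree at most $(r+1)R$. Choose $c_0$ such that $\BQ(\mu_{c_0})$ contains the maximal abelian subfield of $E_0$. Let $\mathbf E_u$ denote the average over the $u\in(\BZ/c_0|\sG|\BZ)^\times$ with $u\equiv1\bmod c_0$. Define a class function on $\sG$, supported on semisimple elements, by
\[ \Psi(s)=\frac{\chi_\St(s)}{\dim\St}\cdot\mathbf E_u\frac{\chi_V(s^u)}{\dim V}. \]
Then $\Psi(1)=1$. By (St1), $\dim(\St\otimes V)\cdot\Psi$ is an average of Galois conjugates of the character of the lift of $\St\otimes V$. In particular, $\Psi=\sum_\tau c_\tau\chi_\tau$ with all $c_\tau\geq0$. By \eqref{rational}, the Galois automorphisms involved fix $\chi_\MM$. Projectivity and Theorem \ref{key} now give
\begin{equation}\label{pairing}
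\sum_\tau c_\tau m_\tau=\frac{\dim\Hom_\sG(\St\otimes V,\bM)}{\dim(\St\otimes V)}\ll\frac Rp\,\iota.
\end{equation}
We next show that $\Psi$ is close to the characteristic function of the identity.

\begin{proposition}\label{variance}
We have $\displaystyle\eta:=\sum_{s\neq1}|\Psi(s)|^2\ll_\epsilon\frac{p^{r+\epsilon}}{R^{r+1}}$.
\end{proposition}

\begin{proof}
Let $s$ be semisimple. Write the Brauer lifts of its eigenvalues as $\exp(2\pi i\theta_j)$ with $\theta\in(\BR/\BZ)^n$, and let $\|s\|=\|\theta\|$ be the largest distance from a $\theta_j$ to $0$. The character of $\bigoplus_{i\leq R}\Sym^i$ at $s$ is the sum of $\exp(2\pi i\,l\cdot\theta)$ over the $l\in\BZ_{\geq0}^n$ with $\sum l_j\leq R$. There are $\asymp R^n$ terms. Summing the geometric series in a coordinate where $\|\theta\|$ is attained, we get
\[ \frac{|\chi_V(s)|}{\dim V}\ll\lambda(s):=(1+R\|s\|)^{-r-1}. \]

The centralizer $C$ of $s$ is the group of points of a connected reductive group of rank $r$, so $|C|\asymp p^r|C|_p^2$. The same holds for $\sG$. By (St1), the conjugacy class $[s]$ thus contributes $O((\mathbf E_u\lambda(s^u))^2)$ to $\eta$. Since $s\mapsto s^u$ permutes the semisimple classes,
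\begin{equation}\label{split}
\eta\ll\Big(\max_{s\neq1}\mathbf E_u\lambda(s^u)\Big)\cdot\sum_{[s]}\lambda(s).
\end{equation}

If $s\neq1$, it has an eigenvalue of order $m$, with $2\leq m\leq p^n$. The residue of $u$ modulo $m$ is uniformly distributed on a subgroup of $(\BZ/m\BZ)^\times$ of index at most $c_0$. Hence
\[ \mathbf E_u\lambda(s^u)\leq\frac{2c_0}{|(\BZ/m\BZ)^\times|}\sum_{i\geq1}\Big(1+\frac{Ri}m\Big)^{-2}\leq\frac{2c_0\,m}{|(\BZ/m\BZ)^\times|\,R}\ll_\epsilon\frac{p^\epsilon}R. \]

It remains to bound the sum in \eqref{split}. A semisimple class of $\sG$ is determined by its eigenvalues. Suitably ordered, $\theta$ lies in a fixed $r$-dimensional subtorus of $(\BR/\BZ)^n$, and satisfies $p\theta=\varsigma\theta$ for some permutation $\varsigma$ of the coordinates. For fixed $\varsigma$, the solutions form a group. A nonzero solution has $\|\theta\|\geq1/(p+1)$: otherwise $p-\varsigma$ would send its smallest lift to a nonzero integer vector of sup norm less than $1$. So the number of classes with $\|s\|\leq\varrho$ is $O((1+p\varrho)^r)$. A dyadic decomposition gives $\sum_{[s]}\lambda(s)\ll(p/R)^r$, and the proposition follows.
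\end{proof}

\begin{theorem}\label{dimension}
We have $\dim\MM\ll_\epsilon\iota|\sG|\cdot p^{-\frac1{r+2}+\epsilon}$.
\end{theorem}

\begin{proof}
The characteristic function of the identity is $|\sG|^{-1}\sum_\tau\dim\tau\cdot\chi_\tau$. By Parseval's identity,
\[ \sum_\tau\Big(c_\tau-\frac{\dim\tau}{|\sG|}\Big)^2=\frac\eta{|\sG|}. \]
Call $\tau$ exceptional if $c_\tau<\dim\tau/(2|\sG|)$. The sum of $(\dim\tau)^2$ over the exceptional $\tau$ is then at most $4\eta|\sG|$. Using Lemma \ref{trivial} for these $\tau$ and \eqref{pairing} for the others, we obtain
\[ \dim\MM=\sum_\tau m_\tau\dim\tau\ll\iota\eta|\sG|+|\sG|\sum_\tau c_\tau m_\tau\ll_\epsilon\iota|\sG|\Big(\frac{p^{r+\epsilon}}{R^{r+1}}+\frac Rp\Big). \]
Take $R=\lfloor p^{(r+1)/(r+2)}\rfloor$.
\end{proof}

\subsection{Limit Multiplicity for $G$.}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal D$ be the Hermitian symmetric domain of $G$. Complex conjugation preserves multiplicities, so we may assume that $\pi$ is holomorphic for the complex structure coming from $X_0$. Its lowest $K$-type defines a bundle $\mW$ of some weight $\kappa$. By Harish-Chandra's criterion, $\pi$ is in the discrete series exactly when $\km\geq r+1$; the limits of discrete series are the case $\km=r$. So $\km\leq r$.

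Put $\Gamma=\Gamma(3)\cap\Gamma(\fn\fp)$. An embedding of $\pi$ in $L^2(\Gamma\dom G)$ is determined by its restriction to the lowest $K$-type, which is a holomorphic section of $\mW$. Hence $m(\pi,\fn\fp)\leq\dim H^0(\Gamma\dom\mathcal D,\mW)$.

The cover $X(\fp)\to X_0$ is Galois of degree $\iota|\sG|$. The preimage of the component $\Gamma(3)\dom\mathcal D$ of $X_0(\BC)$ consists of $\iota|\sG|/[\Gamma(3):\Gamma]$ copies of $\Gamma\dom\mathcal D$, and $\mW$ is pulled back from $X_0$. For large $p$, Theorem \ref{dimension} therefore gives
\begin{equation}\label{final}
\dim H^0(\Gamma\dom\mathcal D,\mW)\ll_\epsilon[\Gamma(3):\Gamma]\cdot p^{-\frac1{r+2}+\epsilon}.
\end{equation}
For the finitely many remaining $p$, \eqref{final} follows in the same way from the second bound of Lemma \ref{trivial}. Since $[\Gamma(3):\Gamma]\leq[\Gamma(1):\Gamma(\fn\fp)]$, the theorem follows.
\end{proof}

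\section{Applications to Growth of Spaces of Modular Forms.}

\subsection{Siegel Modular Forms}
In case (S), the left-hand side of \eqref{final} is the dimension of $M_\kappa(\Gamma)$. As $|Sp_{2g}(\BF_p)|\leq p^{2g^2+g}$, taking $\fn=(1)$ proves Corollary \ref{siegel}. The uniformity in $\fn$ also gives a power saving at most levels.

\begin{corollary}
Let $\kappa_g\leq g$. For each $\epsilon>0$ there is $\delta>0$ such that
\[ \dim M_\kappa(\Gamma(N))\ll_{\kappa,\epsilon}[\Gamma(1):\Gamma(N)]^{1-\delta} \]
for all $N$ outside a set of upper density at most $\epsilon$.
\end{corollary}

\begin{proof}
By Dickman's theorem, if $\delta'>0$ is small enough, then the integers $N$ with no prime factor $p\geq N^{\delta'}$ have density at most $\epsilon$. Those divisible by the square of such a prime have density zero. For the other $N$, apply \eqref{final} with $\fn=(N/p)$.
\end{proof}

\subsection{Comparison With the Sarnak--Xue Conjecture}
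Let $\pi$ be a holomorphic limit of discrete series. Then $p(\pi)=2$, so the exponent of the index conjectured in \cite{SX} is $1+\epsilon$. Since $[\Gamma(1):\Gamma(\fp)]\asymp p^{\dim G}$ for the primes we consider, Theorem \ref{main} gives
\[ m(\pi,\fp)\ll_\epsilon[\Gamma(1):\Gamma(\fp)]^{1-\frac1{(r+2)\dim G}+\epsilon}. \]
This is a counterpart at prime level of the exponent $1-1/\dim G$ obtained in \cite{CE} for cohomological representations in the tower above a fixed prime of degree one.

\end{document}
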